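# Sturm's theorem, unique continuation and null controllability for one-dimensional parabolic equations with measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study real uniformly parabolic equations in one space variable, in divergence or nondivergence form. All coefficients, including the leading one, are only bounded and measurable in $(x,t)$. We prove the full Sturm theorem: at each time the zeros of a solution are isolated, their number does not increase, and it drops at every multiple zero. We also prove strong unique continuation in space, a sharp bound for the number of zeros, and backward uniqueness. In divergence form we prove null controllability from every space-time set of positive measure.

## 1. Introduction

We consider the equations
$$u_t=(au_x+bu)_x+\tilde b\,u_x+Vu, \tag{1}$$
$$u_t=au_{xx}+bu_x+Vu. \tag{2}$$
The coefficients are real measurable functions of $(x,t)$, and our only assumption is
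$$\Lambda^{-1}\le a\le\Lambda,\qquad |b|,\ |\tilde b|,\ |V|\le\Lambda. \tag{3}$$
A solution of (1) is a continuous weak solution with $u_x\in L^2_{\rm loc}$. A solution of (2) is continuous and has $u_t,u_x,u_{xx}\in L^2_{\rm loc}$. When the time interval contains its right endpoint, these properties hold up to that time. Constants $c,C>0$ depend only on $\Lambda$ unless otherwise stated.

### Previous results

Sturm's theorem has two parts. The first says that the number of sign changes of $u(\cdot,t)$ does not increase; see Matano [Ma]. Evans and Williams [EW] showed that this needs little more than continuity of the paths of the underlying diffusion. They noted that finer information on the zero set, such as the immediate disappearance of double zeros, requires nondegeneracy hypotheses.

This finer information is the second part. Angenent [An] proved that zeros are isolated, and that their number drops at multiple zeros, for (2) with $a_t,a_x,a_{xx},b_t,b_x$ bounded. Such statements contain unique continuation and backward uniqueness, and they are closely related to controllability. The best results I know on these questions are the following.

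* **Unique continuation and zeros.** Strong unique continuation in space holds under Lipschitz-type conditions on the leading coefficient [Ch, EF, AV, KT]. Huang and Jiang [HJ] bounded the nodal set at a fixed time, in every dimension, when $a$ is Lipschitz for the parabolic distance.
* **Backward uniqueness.** This is known when $a$ is Lipschitz in time [LM]. Under further hypotheses it is known when $a$ is Osgood continuous [DJP] or of bounded variation [Ta] in time. It fails in two space dimensions, even for Hölder coefficients [Mi].
* **Null controllability.** Carleman estimates treat regular $a$ [FI]. In one dimension, Fernández-Cara and Zuazua [FZ] treated $a=a(x)$ of bounded variation, and Alessandrini and Escauriaza [AE] treated measurable *time-independent* coefficients; see also [MRR]. Control from arbitrary space-time sets of positive measure is known for the heat equation [AEWZ]. It was recently extended to the heat equation with a bounded potential $V(x,t)$, by Zhu [Zhu] in one dimension and by Wang and Zhang [WZ] in all dimensions.

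All these results assume regularity of $a$ in at least one variable. We show that in one space dimension none is needed. To my knowledge, each of the following statements is new already for $u_t=(a(x,t)u_x)_x$.

### Main results

**Theorem 1.** *Let $u$ be a bounded solution of (1) or (2) in $Q=(-5,5)\times(-1,0]$. Suppose that $A=\max_{[-1,1]}|u(\cdot,0)|>0$, and put $\mathcal N=1+\log(\sup_Q|u|/A)$. Then:*

*(a) $u(\cdot,0)$ has at most $C\mathcal N$ zeros in $[-1,1]$;*

*(b) every measurable $E\subset[-1,1]$ of positive measure satisfies*
$$\sup_E|u(\cdot,0)|\ge (|E|/4)^{C\mathcal N}A.$$

The linear bound in (a) is sharp for every equation (1); see the end of Section 7.

**Corollary 2 (strong unique continuation).** *Let $u$ solve (1) or (2) in $I\times(s,t]$, where $I$ is an open interval. Either $u(\cdot,t)\equiv0$ on $I$, or all zeros of $u(\cdot,t)$ are isolated and of finite order.*

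Indeed, rescaling a small rectangle to $Q$ preserves (3). By Theorem 1, one of the two alternatives holds near each point of $I$, and $I$ is connected.

**Theorem 3 (backward uniqueness).** *Let $u$ solve (1) or (2) in $\mathbb R\times(0,T]$, with $|u|\le He^{\omega x^2}$ for some $H,\omega>0$. If $u(\cdot,T)\equiv0$, then $u\equiv0$.*

Call a zero of $u(\cdot,t)$ *multiple* if $u(\cdot,t)$ does not change sign there. For (2), where $u_x$ is continuous, call every zero with $u_x=0$ multiple.

**Theorem 4 (Sturm's theorem).** *Let $u$ solve (1) or (2) near $[\alpha,\beta]\times(0,T)$, with $u(\alpha,t)\ne0$ and $u(\beta,t)\neq0$ for all $t$. Then the number $Z(t)$ of zeros of $u(\cdot,t)$ in $[\alpha,\beta]$ is finite and nonincreasing. If $u(\cdot,t_0)$ has a multiple zero there, then*
$$Z(t_2)\le Z(t_1)-2\qquad\text{whenever } t_1<t_0<t_2.$$
*The same holds for nonzero $x$-periodic solutions, with zeros counted over one period.*

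**Theorem 5 (null controllability).** *Consider (1) on $(0,1)\times(0,T)$ with Dirichlet or Neumann ($au_x+bu=0$) boundary conditions. Let $G\subset(0,1)\times(0,T)$ have positive measure. There is a constant $C_G$, depending only on $\Lambda,T,G$, with the following properties.*

*(a) Every solution satisfies $\|u(T)\|_{L^\infty}\le C_G\iint_G|u|$.*

*(b) For every $u_0\in L^2(0,1)$ there is $f$, with $\|f\|_{L^\infty}\le C_G\|u_0\|_{L^1}$, such that the equation with source $f1_G$ has a solution with $u(0)=u_0$ and $u(T)=0$.*

*(c) Statement (b) remains true if the coefficients also depend continuously on $u$, subject to (3).*

*If $G=E\times(0,T)$ and $T\le1$, one can take $C_G=e^{C/T}$ with $C=C(\Lambda,|E|)$.*

Part (c) gives null controllability of quasilinear equations in any time and for data of any size. For earlier results with small data, see [Zha].

### Method

We compare two estimates. First, a function that behaves like a bounded solution at scale $K$, and oscillates $N$ times at scale $1$, has amplitude at most $K^{-cN}$. Second, one can construct a solution, with a source on a prescribed arc, that oscillates $N$ times with amplitude $e^{-CN}$.

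We place the arc where $u$ is positive and not too small, so that the source creates no new nodal domains. If $u$ were very small where the constructed solution oscillates, their sum would contradict the first estimate. This gives propagation of smallness, and hence null controllability. Null controllability then allows us to erase the small oscillations of $u$ and count its zeros.

The first estimate is a version of Landis's growth lemma for narrow domains [La]. The second uses the determinants of Karlin and McGregor [KM], which Zhu [Zhu] used for $a=1$ by comparison with an explicit sine determinant. Perturbing a function without changing its sign pattern is an idea from the theory of widths of totally positive kernels [Pi].

## 2. Preliminaries

Extend the coefficients to $\mathbb R^2$, preserving (3). For a closed rectangle $R$, let $\partial_pR$ be the union of its bottom and its two vertical sides. A *solution on $R$* is continuous on $R$ and solves the equation off $\partial_pR$.

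A function $f$ *alternates* at $y_1<\dots<y_n$ *with amplitude* $\eta>0$ if the values $f(y_i)$ alternate in sign and $|f(y_i)|\ge\eta$. We write $\Sigma(f;I)$ for the number of sign changes of $f$ on $I$.

### Standard facts

We use the basic energy theory and the following classical results.

**Gaussian bounds** [Ar]. Equation (1) has a continuous fundamental solution $\Gamma$ satisfying the Chapman–Kolmogorov identity. For $0<t-s\le1$,
$$\frac{c}{\sqrt{t-s}}\,e^{-C(x-\xi)^2/(t-s)}\le\Gamma(x,t;\xi,s)\le\frac{C}{\sqrt{t-s}}\,e^{-c(x-\xi)^2/(t-s)}. \tag{4}$$
For bounded $f$, the function $S(t,s)f=\int\Gamma(\cdot,t;\xi,s)f(\xi)\,d\xi$ is the unique bounded solution with data $f$ on each finite time interval. It is continuous up to $t=s$ if $f$ is continuous. Fix $C_0\ge1$ such that, for $0<t-s\le1$,
$$C_0^{-1}\le S(t,s)1\le C_0,\qquad \Gamma\le C_0(t-s)^{-1/2}.$$

**Estimates for (2)** [Kr]. For solutions of (2), $u_x$ is continuous. On interior subrectangles, $\sup|u_x|+\|u_{xx}\|_{L^2}$ is bounded by a constant times $\sup|u|$. By mollifying the coefficients and solving with initial data $1$ at an earlier time, one obtains on any strip $\mathbb R\times[s,t]$ a positive solution $h$ with $h$, $1/h$ and $h_x$ bounded. The bounds depend only on $\Lambda$ and $t-s$.

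**Strong minimum principle.** A nonnegative solution of (1) or (2) in $I\times(s,t]$, with $I$ an open interval, vanishes identically if it vanishes at a point of $I\times\{t\}$. This follows from Harnack's inequality [AS, KS].

The last fact implies the following **comparison principle**. Let $O\subset R\setminus\partial_pR$ be relatively open in $R$. If $z$ is continuous on $\overline O$, solves the equation in $O$, and is nonpositive on $\overline O\setminus O$, then $z\le0$ in $O$. To see this, take a positive solution $h$. If $\lambda=\max z/h>0$, the strong minimum principle for $\lambda h-z$ gives a contradiction at an earliest maximum point.

In particular, if $u$ is a solution on $R$, every component of $\{u\ne0\}$ meets $\partial_pR$.

**Reflection.** A Dirichlet or Neumann solution on $(0,1)$ extends, by odd or even reflection, to a $2$-periodic solution on $\mathbb R$. The coefficients $a,V$ are reflected evenly and $b,\tilde b$ oddly, which preserves (3). Thus Theorems 3 and 4 also apply to these boundary problems.

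### Two lemmas on paths

We use the planar fact that two paths in a rectangle must meet if their endpoints interlace on the boundary. The first lemma is the classical part of Sturm's theorem, and holds for both equations.

**Lemma 6.** *Let $v$ be a solution on $R=[\alpha,\beta]\times[s,t]$, and let $\alpha\le x_-<x_+\le\beta$. Suppose that paths $\gamma_\pm\subset\{v\neq0\}$ join $(x_\pm,t)$ to the bottom of $R$. Then*
$$\Sigma(v(\cdot,t);[x_-,x_+])\le\Sigma(v(\cdot,s);[\alpha,\beta]).$$

*Proof.* Let $v(\cdot,t)$ alternate at $y_1<\dots<y_n$ in $(x_-,x_+)$. The component of $\{v\ne0\}$ containing $(y_i,t)$ meets $\partial_pR$. If it meets a vertical side, it meets $\gamma_-$ or $\gamma_+$, and so contains that path. In every case it contains a path from $(y_i,t)$ to a point $(\xi_i,s)$. Consecutive paths are disjoint, so $\xi_1<\dots<\xi_n$. ∎

From here through Section 7 we consider only (1).

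On a rectangle $R=[x_0-\rho,x_0+\rho]\times[t_0-\tau,t_0]$ with $\tau\le1$ there is a *barrier*: a solution $\Phi\ge0$ such that
$$\Phi\ge1\ \text{ on the vertical sides},\qquad \Phi\le Ce^{-c\rho^2/\tau}\ \text{ for }|x-x_0|\le\rho/2. \tag{5}$$
By (4), one can take $\Phi=C\,S(t,t_0-\tau)\phi$. Here $0\le\phi\le1$ is continuous, vanishes for $|x-x_0|\le3\rho/4$, and equals $1$ for $|x-x_0|\ge\rho$.

**Lemma 7.** *There are $C_1,c_1>0$ with the following property. Let $u$ be a solution on this rectangle, with $|u|\le1$ and $u(x_0,t_0)=A\ge C_1e^{-c_1\rho^2/\tau}$. Then a simple polygonal path in $\{u>A/C_1\}$ joins $(x_0,t_0)$ to the bottom of $R$.*

*Proof.* Let $P$ be the component of $\{u>A/C_1\}$ containing $(x_0,t_0)$. If $P$ misses the bottom, comparison on $P\setminus\partial_pR$ gives
$$u\le C_0(A/C_1)\,S(t,t_0-\tau)1+\Phi.$$
Let $c_1$ be the constant $c$ in (5). At $(x_0,t_0)$ we obtain $A\le(C_0^2+C)A/C_1$, which is false for large $C_1$. ∎

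## 3. Many oscillations force small amplitude

For an integer $N\ge1$ put
$$B_N(r)=[-r,r]\times[-r^2/N,0].$$
Call a function $U:B\to[-1,1]$ on a closed rectangle *admissible* if:

1. $\max(-U,0)$ is continuous, and $U$ solves (1) on $\{U<0\}\setminus\partial_pB$;
2. $\{U>0\}$ is relatively open, and each of its components meets $\partial_pB$.

Solutions bounded by $1$ are admissible. An admissible function need not satisfy any equation where it is positive.

**Lemma 8.** *There are an integer $N_0\ge3$ and $c_2>0$ with the following property. Let $N\ge N_0$ and $k\ge1$ be integers, and let $4^kr^2\le N$. Suppose that $U$ is admissible on $B=B_N(2^kr)$, and that $U(\cdot,0)$ alternates at $N$ points of $[-r,r]$ with amplitude $\eta$. Then $\eta\le e^{-c_2kN}$.*

*Proof.* The function $U(\cdot,0)$ is negative at $n\ge N/3$ of the points. Between any two of these lies a point joined to $\partial_pB$ by a path in $\{U>0\}$. Hence they belong to distinct components $\Omega_1,\dots,\Omega_n$ of $\{U<0\}$. The functions $v_j=-U1_{\Omega_j}$ are continuous.

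Fix $\rho=2^ir$ with $0\le i<k$, and put $H_j=\max_{B_N(2\rho)}v_j$. We claim that at least half of the indices $j$ satisfy
$$\max_{B_N(\rho)}v_j\le e^{-2c_2N}H_j. \tag{6}$$

Let $\Phi$ be the barrier on $B_N(2\rho)$. Put $z_j=(v_j-H_j\Phi)^+$ there, and extend it by zero to $|x|>2\rho$. Comparison on $\{z_j>0\}$ gives $z_j(t)\le S(t,s)z_j(s)$ for $-4\rho^2/N\le s<t\le0$. Let $\sigma_j(s)$ be the measure of $\{x\in[-2\rho,2\rho]:v_j(x,s)>0\}$. Then
$$\|z_j(t)\|_\infty\le C_0\min\Big\{1,\frac{\sigma_j(s)}{\sqrt{t-s}}\Big\}\|z_j(s)\|_\infty,\qquad \sum_j\sigma_j(s)\le4\rho. \tag{7}$$

Set
$$L=48e^2C_0^2,\qquad \ell=L\rho/N,\qquad m=\lfloor3N/L^2\rfloor,\qquad s_p=-4\rho^2/N+p\ell^2.$$
Then $s_m\le-\rho^2/N$. For $0\le p<m$, call $p$ *bad for $j$* if $\sigma_j(s_p)>16\rho/n$. Each $p$ is bad for at most $n/4$ indices. So at least half of the indices $j$ have at most $m/2$ bad values of $p$.

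Fix such a $j$ and apply (7) from $s_p$ to $s_{p+1}$. The factor is at most $C_0$ if $p$ is bad, and at most $48C_0/L=e^{-2}/C_0$ otherwise. Thus $\|z_j(s_m)\|_\infty\le e^{-m}H_j$. By (5) and (7), on $B_N(\rho)$ we have
$$v_j\le z_j+H_j\Phi\le(C_0e^{-m}+Ce^{-cN})H_j.$$
This proves (6) for suitable $N_0$ and $c_2$.

Some index $j$ therefore satisfies (6) for at least $k/2$ values of $i$. For this index, $\eta\le\max_{B_N(r)}v_j\le e^{-c_2kN}$. ∎

## 4. Constructing oscillating solutions

Let $M=2N$ and $\mathcal W=\{x\in\mathbb R^M:x_1<\dots<x_M\}$. For $x,\xi\in\mathcal W$ put
$$\Delta(x,t;\xi,s)=\det[\Gamma(x_i,t;\xi_j,s)]_{i,j=1}^M.$$
For $s<t'<t$ we have
$$\Delta\ge0,\qquad \Delta(x,t;\xi,s)=\int_{\mathcal W}\Delta(x,t;\zeta,t')\,\Delta(\zeta,t';\xi,s)\,d\zeta. \tag{8}$$

The identity is the Cauchy–Binet formula. The inequality is that of Karlin and McGregor, and we recall a proof. Let $f_1,\dots,f_M\ge0$ be smooth, with disjoint compact supports ordered from left to right. For smooth coefficients, $\det[(S(t,s)f_j)(x_i)]$ solves a linear parabolic equation in $\mathcal W$. It vanishes on $\partial\mathcal W$ and at infinity, and initially equals $\prod_i f_i(x_i)$. Hence it is nonnegative. This passes to measurable coefficients by mollification, since the solutions converge in $L^2$ by the energy estimate. Finally let $f_j$ tend to $\delta_{\xi_j}$.

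Call $x\in\mathcal W$ *$\sigma$-separated* if $x_{i+1}-x_i\ge\sigma$ for all $i$.

**Lemma 9.** *Suppose that $\rho^2/(2N)\le t-s\le\rho^2/N\le1$. If $x$ and $\xi$ are $\rho/(4M)$-separated and $\|x-\xi\|_\infty\le10\rho$, then*
$$\Delta(x,t;\xi,s)\ge(e^{-CN}/\rho)^M.$$

*Proof.* Let $L\ge32$ be an integer to be chosen. Divide $[s,t]$ into $m=L^2N$ steps of length $\ell^2$, with endpoints $t_k$. Then
$$\frac{\rho}{\sqrt2LN}\le\ell\le\frac{\rho}{LN}.$$
The vectors $p^k=\xi+(k/m)(x-\xi)$ are $L\ell/8$-separated, and $\|p^{k+1}-p^k\|_\infty\le\ell$.

Suppose that $\|\zeta^k-p^k\|_\infty\le\ell$ for each $k$. Then $\zeta^k\in\mathcal W$, and
$$|\zeta_i^{k+1}-\zeta_i^k|\le3\ell,\qquad |\zeta_i^{k+1}-\zeta_j^k|\ge(L|i-j|/8-3)\ell.$$
By (4), the matrix $[\ell\,\Gamma(\zeta_i^{k+1},t_{k+1};\zeta_j^k,t_k)]$ has diagonal entries at least some $c_*>0$ independent of $L$. Its off-diagonal row sums are at most $C\sum_{q\ge1}e^{-c(Lq/8-3)^2}$. Choose $L$ so that this is at most $c_*/2$.

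By Gershgorin's theorem, all eigenvalues of the matrix have modulus at least $c_*/2$. Its determinant is nonnegative, so it is at least $(c_*/2)^M$. Now iterate (8), and restrict each intermediate integration to the cube $\|\zeta^k-p^k\|_\infty\le\ell$. This gives
$$\Delta(x,t;\xi,s)\ge\Big(\frac{c_*}{2\ell}\Big)^{Mm}(2\ell)^{M(m-1)}=\Big(\frac{c_*^m}{2\ell}\Big)^M\ge\Big(\frac{e^{-CN}}\rho\Big)^M.\qquad∎$$

**Lemma 10.** *Let $\tau=r^2/N\le1/2$. Let $E\subset[-r,r]$ satisfy $|E|\ge2\mu r$, where $0<\mu\le1$. Let $\gamma\subset[-2r,2r]\times[-2\tau,-\tau]$ be a simple polygonal arc that joins the lines $t=-2\tau$ and $t=-\tau$, and meets them only at its endpoints. Then there is $w:\mathbb R\times(-\infty,0]\to[-1,1]$ such that:*

* *$w$ solves (1) off $\gamma$, and $w=0$ for $t<-2\tau$;*
* *$w(\cdot,0)$ alternates at $N$ points of $E$ with amplitude $(\mu/2)^{CN}$.*

*Proof.* **Step 1: a family of solutions off $\gamma$.** Let $(\kappa,-\tau)$ be the upper endpoint of $\gamma$. For bounded $f$ supported in $[3r,5r]$, define $w_f$ as follows.

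* For $t<-2\tau$, put $w_f=0$.
* For $-2\tau\le t\le-\tau$, put $w_f=S(t,-2\tau)f$ to the left of $\gamma$, and $w_f=0$ elsewhere.
* For $t>-\tau$, put $w_f(t)=S(t,-\tau)\big[1_{(-\infty,\kappa)}S(-\tau,-2\tau)f\big]$.

Away from $\gamma$ the traces agree on both horizontal lines. On the lower line this is because $f$ vanishes to the left of $\gamma$. Hence $w_f$ is a solution off $\gamma$. Also $|w_f|\le C_0^2\|f\|_\infty$.

A maximal subset of $E$ with spacing at least $\mu r/M$ has at least $M$ points. So there is a $\mu r/M$-separated vector $y\in E^M$. Let $J_j$ be the interval with centre $3r+jr/M$ and radius $r/(4M)$, and put
$$F_{ij}=w_{1_{J_j}}(y_i,0),\qquad 1\le i,j\le M.$$
The matrix $F$ is nonnegative, with row sums at most $C_0^2$. By Cauchy–Binet,
$$\det F=\int_{\prod_j J_j}\int_{\{\zeta\in\mathcal W:\ \zeta_M<\kappa\}}\Delta(y,0;\zeta,-\tau)\,\Delta(\zeta,-\tau;\xi,-2\tau)\,d\zeta\,d\xi. \tag{9}$$

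**Step 2: a lower bound for $\det F$.** Let $m\ge0$ be the least integer with $2^{-m}\le\mu$, and let $q_j=-4r+jr/M$. For $0\le k\le m$ put
$$\rho_k=2^{-k}r,\qquad p^k=(1-2^{-k})y+2^{-k}q,\qquad \mathcal Z_k=\{\zeta:\|\zeta-p^k\|_\infty\le\rho_k/(4M)\}.$$
Put also $\rho_{-1}=r$ and $\mathcal Z_{-1}=\prod_jJ_j$. Each cube $\mathcal Z_k$ has volume $(\rho_k/(4N))^M$ and consists of $\rho_k/(2M)$-separated vectors. On $\mathcal Z_0$ we have $\zeta_M<-2r\le\kappa$.

Consider chains that start in $\mathcal Z_{-1}$ at time $-2\tau$, lie in $\mathcal Z_k$ at time $-4^{-k}\tau$ for $0\le k\le m$, and end at $y$ at time $0$. The step starting in $\mathcal Z_k$ has duration $\rho_k^2/N$ or $3\rho_k^2/(4N)$. Its displacement is at most $10\rho_k$, and both its ends are $\rho_k/(4M)$-separated. So Lemma 9 applies with $\rho=\rho_k$. By (8) and (9),
$$\det F\ge\eta^M,\qquad\text{where }\ \eta=\Big(\frac{e^{-CN}}{4N}\Big)^{m+2}\ge(\mu/2)^{C'N}.$$

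**Step 3: a well-conditioned submatrix.** Let $D_k$ be the largest absolute value of a $k\times k$ minor of $F$. Then $D_{2N}\ge\eta^{2N}$, all $D_k$ are positive, and $D_N\le C_0^{2N}$. So some $k\in\{N+1,\dots,2N\}$ satisfies
$$D_k/D_{k-1}\ge\eta^2/C_0^2.$$
Take a $k\times k$ submatrix attaining $D_k$. By Cramer's rule, the entries of its inverse are at most $C_0^2/\eta^2$ in modulus. Hence there is $f=\sum_j\lambda_j1_{J_j}$, with $\|f\|_\infty\le2NC_0^2/\eta^2$, such that $w_f(\cdot,0)$ takes the values $1,-1,1,\dots$ at $k$ of the points $y_i$, in order. Take $w=\eta^2w_f/(2NC_0^4)$. ∎

## 5. Propagation of smallness and backward uniqueness

**Proposition 11.** *After increasing $N_0$, there is $c_0\in(0,1)$ with the following property. For each $\mu\in(0,1]$ there are $K\ge4$ and $C_\mu\ge1$, depending only on $\Lambda$ and $\mu$, such that the following holds. Let $N\ge N_0$ and $K^2r^2\le N$. Let $u$ be a solution of (1) on $B_N(Kr)$ with*
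$$|u|\le1,\qquad\max_{B_N(r)}|u|\ge e^{-c_0N}.$$
*Then $\sup_E|u(\cdot,0)|\ge e^{-C_\mu N}$ for every measurable $E\subset[-r,r]$ with $|E|\ge2\mu r$.*

*Proof.* Put $\tau=r^2/N$ and $c_0=\min(c_1/4,1/2)$. Let $K=2^k$, with $k\ge2$ to be chosen, and write $B=B_N(Kr)$. We may assume that $u(x_0,t_0)\ge e^{-c_0N}$ at some point of $B_N(r)$.

For large $N_0$, Lemma 7 applies on $[x_0-r,x_0+r]\times[-2\tau,t_0]$. A subarc $\gamma$ of the resulting path satisfies the hypotheses of Lemma 10, and
$$u>\delta:=e^{-c_0N}/C_1\quad\text{on }\gamma.$$
Let $w$ be given by Lemma 10, with amplitude $\eta=(\mu/2)^{CN}$. Put
$$U=\tfrac12\big(u+\tfrac\delta2w\big).$$

We check that $U$ is admissible on $B$. It is bounded by $1$, positive near $\gamma$, and a solution off $\gamma$. This gives the first condition, and shows that $\{U>0\}$ is relatively open. By comparison, each component of $\{U>0\}$ not containing $\gamma$ meets $\partial_pB$. The component containing $\gamma$ contains a point $(x',t')$ with $t'<-2\tau$. On $B\cap\{t\le t'\}$ the function $U=u/2$ is a solution, so this component also meets $\partial_pB$.

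Suppose that $\sup_E|u(\cdot,0)|\le\delta\eta/4$. Then $U(\cdot,0)$ alternates at $N$ points with amplitude $\delta\eta/8$. Lemma 8 gives
$$\frac{e^{-c_0N}(\mu/2)^{CN}}{8C_1}\le e^{-c_2kN}.$$
For large $k=k(\Lambda,\mu)$, this is false for every $N$. Hence $\sup_E|u(\cdot,0)|>\delta\eta/4\ge e^{-C_\mu N}$. ∎

**Proof of Theorem 3 for (1).** Take $K$ from Proposition 11 with $\mu=1$. Choose $\tau>0$ with $K^2\tau<\min(1,T)$ and $\omega K^2\tau\le c_0/2$. Put $r=\sqrt{N\tau}$, and translate the boxes so that their tops are at time $T$.

On $B_N(Kr)$ we have $|u|\le He^{c_0N/2}$. Since $u(\cdot,T)=0$, Proposition 11 forces
$$|u|\le He^{-c_0N/2}\quad\text{on }[-\sqrt{N\tau},\sqrt{N\tau}]\times[T-\tau,T].$$
Letting $N\to\infty$ gives $u=0$ on $\mathbb R\times[T-\tau,T]$. The same argument applies at any positive time at which $u$ vanishes. Therefore $\inf\{s:u=0\text{ on }\mathbb R\times[s,T]\}=0$. ∎

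## 6. Proof of Theorem 5

**(a)** Write $G_t=\{x:(x,t)\in G\}$. Choose $\mu>0$ such that $\mathcal T=\{t:|G_t|\ge4\mu\}$ has positive measure. In this proof, constants may also depend on $\mu$. Extend $u$ by reflection, and let $\|\cdot\|$ denote the supremum norm.

Let $0<s<t$ with $d=t-s\le1$, $t\in\mathcal T$ and $u(t)\ne0$. On $\mathbb R\times[s,t]$ we have $|u|\le H:=C_0\|u(s)\|$. By Chebyshev's inequality, there is $E\subset G_t$ with $|E|\ge2\mu$ on which $|u(\cdot,t)|\le\|u(t)\|_{L^1(G_t)}/(2\mu)$. Apply Proposition 11 to $u/H$, with $r=1$ and
$$N=\Big\lceil N_0+\frac{K^2}d+\frac1{c_0}\log\frac H{\|u(t)\|}\Big\rceil.$$
With $\theta=c_0/C_\mu\in(0,1)$, the conclusion rearranges to
$$\|u(t)\|\le e^{C/d}\,\|u(t)\|_{L^1(G_t)}^{\theta}\,\|u(s)\|^{1-\theta}. \tag{10}$$
This also holds if $u(t)=0$.

We iterate in time, following the telescoping method of [PW]. Let $t_*\in(0,T)$ be a density point of $\mathcal T$, and put
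$$q=1-\theta/2,\qquad t_k=t_*+\lambda q^k,\qquad d_k=t_k-t_{k+1}.$$
Choose $\lambda\le\min(1,T-t_*)$ so small that $|(t_{k+1},t_k)\setminus\mathcal T|\le d_k/3$ for all $k\ge0$.

Put $\mathcal O=\iint_G|u|$. The set $\mathcal T\cap(t_{k+1}+d_k/3,t_k)$ has measure at least $d_k/3$, so it contains a time $t$ with $\|u(t)\|_{L^1(G_t)}\le3\mathcal O/d_k$. Use (10) with $s=t_{k+1}$, together with $\|u(t_k)\|\le C_0\|u(t)\|$. This gives
$$\|u(t_k)\|\le e^{C/d_k}\,\mathcal O^\theta\,\|u(t_{k+1})\|^{1-\theta}.$$
The norms $\|u(t_k)\|$ are bounded, and $\sum_k(1-\theta)^k/d_k\le C/\lambda$. Iteration therefore yields $\|u(t_0)\|\le e^{C/\lambda}\mathcal O$. Evolving from $t_0$ to $T$ proves (a). If $G=E\times(0,T)$ and $T\le1$, take $t_*=\lambda=T/2$ to get the constant $e^{C/T}$.

**(b)** The adjoint equation is
$$-\varphi_t=(a\varphi_x-\tilde b\varphi)_x-b\varphi_x+V\varphi.$$
After time reversal it has the form (1), with the same type of boundary condition. So (a), applied to the time-reversed set, gives $\|\varphi(0)\|\le C_G\iint_G|\varphi|$ after enlarging $C_G$. By the Hahn–Banach theorem there is $f$, with $\|f\|_\infty\le C_G\|u_0\|_{L^1}$, such that
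$$\iint_Gf\varphi=-\int_0^1u_0\,\varphi(0)$$
for all adjoint solutions. The controlled solution then satisfies $\int u(T)\varphi(T)=0$ for every $\varphi(T)\in L^2$. Hence $u(T)=0$.

**(c)** Fix $u_0$. Consider all solutions of the linear controlled equations with initial value $u_0$, coefficients satisfying (3), and $\|f\|_\infty\le C_G\|u_0\|_{L^1}$. By the energy estimate and the Aubin–Lions lemma, they lie in a compact convex set $\mathcal K\subset L^2((0,1)\times(0,T))$.

For $z\in\mathcal K$, let $\Psi(z)$ be the set of such solutions for which the coefficients are evaluated at $(x,t,z(x,t))$ and $u(T)=0$. This set is convex, and it is nonempty by (b). The graph of $\Psi$ is closed: along a subsequence, the coefficients converge almost everywhere, while the derivatives and controls converge weakly. The Kakutani–Fan–Glicksberg theorem gives $u\in\Psi(u)$. ∎

## 7. Proof of Theorem 1 for (1)

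Put $R_0=[-4,4]\times[-1/2,0]$. We prove both conclusions under the weaker assumptions that $u$ solves (1) in $Q$ and
$$|u|\le1\ \text{ on }R_0,\qquad A=\max_{[-1,1]}|u(\cdot,0)|\ge e^{-\mathcal N},\qquad\mathcal N\ge1. \tag{11}$$

**Step 1: two paths on which $u$ is not too small.** Take $K$ from Proposition 11 with $\mu=1/4$, and put $r=1/(10K)$. Suppose that $|x|\le2$ and $|u(x,0)|\ge e^{-\nu}$, with $\nu\ge1$. Apply the proposition centred at $x$, with $N=N_0+\lceil\nu/c_0\rceil$. It shows that each of the intervals $[x-r,x-r/2]$ and $[x+r/2,x+r]$ contains a point where $|u(\cdot,0)|\ge e^{-C\nu}$.

Repeating this a bounded number of times, we find $x_+\in[1.4,1.6]$ and $x_-\in[-1.6,-1.4]$ with $|u(x_\pm,0)|\ge e^{-C\mathcal N}$. Now apply Lemma 7 with $\rho=1/5$ and $\tau=c/\mathcal N\le1/4$, where $c$ is small. We obtain paths $\gamma_\pm\subset[-2,2]\times[-\tau,0]$ from $(x_\pm,0)$ to the line $t=-\tau$, on which
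$$|u|>\delta_0:=e^{-C'\mathcal N}.$$

**Step 2: erasing small oscillations.** Let $\delta>0$. Choose a continuous $g$ with compact support in $(-5,5)$, such that $|g|\le\delta$ and
$$g=\max\{-\delta,\min\{u(\cdot,-\tau),\delta\}\}\quad\text{on }[-2,2].$$
Apply Theorem 5(b), rescaled, to the Dirichlet problem on $(-5,5)\times(-\tau,0)$ with control in $(3,5)$. We obtain a function $z$ which is a solution on $[-2,2]\times[-\tau,0]$ and satisfies
$$z(-\tau)=g,\qquad z(0)=0,\qquad |z|\le e^{C/\tau}\delta.$$
The last bound follows from the bound on the control, Duhamel's formula and (4). Choose $\delta=e^{-C/\tau}\delta_0$. Then $|z|\le\delta_0$ and $\log(1/\delta)\le C\mathcal N$.

The solution $v=u-z$ does not vanish on $\gamma_\pm$, and $v(\cdot,0)=u(\cdot,0)$. By Lemma 6,
$$\Sigma(u(\cdot,0);[-1,1])\le\Sigma(v(\cdot,-\tau);[-2,2]).$$
Suppose that $v(\cdot,-\tau)$ alternates at $n$ points of $[-2,2]$. By the choice of $g$, the function $u(\cdot,-\tau)$ alternates at those points with amplitude $\delta$. If $n\ge\max(N_0,64)$, apply Lemma 8 to $u$ with $r=2$ and $k=1$, on the box $[-4,4]\times[-\tau-16/n,-\tau]\subset R_0$. It gives $\delta\le e^{-c_2n}$. In all cases $n\le C\mathcal N$. We have shown that (11) implies
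$$\Sigma(u(\cdot,0);[-1,1])\le C_2\mathcal N. \tag{12}$$

**Step 3: proof of (b).** Let $N=18+\lceil C_2(\mathcal N+2)\rceil$. Apply Lemma 10 with $r=3$, $\mu=|E|/6$, and $\gamma$ a vertical segment on the line $x=6$. The resulting $w$ is a solution in $Q$.

The solution $\frac12(u+\frac A2w)$ satisfies (11) with $\mathcal N+2$ in place of $\mathcal N$. By (12), at time $0$ it cannot alternate at $N$ points of $[-1,1]$. Hence at one of the alternation points of $w$ in $E$,
$$|u(\cdot,0)|\ge\tfrac A2(|E|/12)^{CN}.$$
Since $|E|\le2$ and $N\le C\mathcal N$, this proves (b).

**Step 4: proof of (a).** Suppose that $u(\cdot,0)$ has $n$ distinct zeros in $[-1,1]$. By (b), each of the $n-1$ intervals between them contains a point where $u(\cdot,0)\ne0$. Replacing $u$ by $-u$ if necessary, we may assume that at least half of these values are positive.

Let $h=S(t,-1)1$. For small $\varepsilon>0$, the function $(u-\varepsilon h)(\cdot,0)$ is positive at those points and negative at all $n$ zeros. So it has at least $n-1$ sign changes. Applying (12) to $\frac12(u-\varepsilon h)$ gives $n-1\le C_2(\mathcal N+2)$. ∎

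**Sharpness.** Take $E=[-1,1]$ and any $N\ge18$ in the construction of Step 3. The solution $w$ has at least $N-1$ zeros in $[-1,1]$ at time $0$, and its index $\mathcal N$ is at most $CN$.

## 8. Equations in nondivergence form

Let $u$ solve (2), and let $h$ be the positive solution from Section 2. Then $v=u/h$ and $p=v_x$ satisfy
$$v_t=av_{xx}+\hat b\,v_x,\qquad p_t=(ap_x+\hat b\,p)_x,\qquad \hat b=b+2ah_x/h. \tag{13}$$
The coefficient $\hat b$ is bounded, so $p$ solves an equation of the form (1).

**Proof of Theorem 3 for (2).** By the interior estimates, $p$ satisfies a growth bound of the same type as $u$ on $\mathbb R\times[s,T]$, for each $s>0$. Since $p(\cdot,T)=0$, the result for (1) gives $p\equiv0$. Then $v_t=0$, so $v\equiv0$. ∎

**Proof of Theorem 1 for (2).** It suffices to treat $v$. Normalize $\sup_Q|v|=1$, and put $A'=\max_{[-1,1]}|v(\cdot,0)|\ge e^{-C\mathcal N}$. We have $|p|\le C$ on $R_0$.

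If $|p(\cdot,0)|\le A'/4$ on $[-1,1]$, then $|v(\cdot,0)|\ge A'/2$ there, and both conclusions hold.

Otherwise $p/C$ satisfies (11) with $C\mathcal N$ in place of $\mathcal N$. So $p(\cdot,0)$ has at most $C\mathcal N$ zeros in $[-1,1]$, and Rolle's theorem gives (a).

For (b), put $\varepsilon=\sup_E|v(\cdot,0)|$. On each interval $J$ where $v(\cdot,0)$ is monotone, $\int_{E\cap J}|p(\cdot,0)|\le2\varepsilon$. Hence $\int_E|p(\cdot,0)|\le C\mathcal N\varepsilon$. So $|p(\cdot,0)|\le C\mathcal N\varepsilon/|E|$ on a set of measure at least $|E|/2$. Conclusion (b) for $p$ gives
$$(|E|/8)^{C\mathcal N}A'/4\le C\mathcal N\varepsilon/|E|.$$
This proves (b) for $v$ after increasing $C$. ∎

## 9. Proof of Theorem 4

By Corollary 2, $Z(t)$ is finite. Write $Z(t)=\Sigma(t)+Y(t)$, where $\Sigma(t)$ counts the zeros with a sign change and $Y(t)$ counts the others. Lemma 6, with the vertical sides as paths, shows that $\Sigma$ is nonincreasing.

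**Zeros without a sign change.** Fix $t_0$, and surround the zeros of $u(\cdot,t_0)$ by disjoint closed intervals. Choose $\varepsilon>0$ so that $u\ne0$ at their endpoints for $t_0-\varepsilon\le t\le t_0$.

Consider an interval $J$ whose zero is not a sign change, say with $u(\cdot,t_0)\ge0$ on $J$. By the strong minimum principle, $u$ takes negative values on $J$ at times arbitrarily close to $t_0$ from below. By comparison, it does so at every time in $[t_0-\varepsilon,t_0)$. So $J$ contains at least two sign changes at each such time. Each of the other intervals contains at least one. With the monotonicity of $\Sigma$, this gives
$$\Sigma(t_1)\ge\Sigma(t_0)+2Y(t_0)\ge Z(t_0)\qquad\text{for all }t_1<t_0. \tag{14}$$

Thus $Z$ is nonincreasing. If $Y(t_0)>0$ and $t_1<t_0<t_2$, then
$$Z(t_1)\ge\Sigma(t_0)+2\ge Z(t_2)+2.$$
In particular, $Y$ is positive at only finitely many times in any compact interval.

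**Multiple zeros with a sign change.** These arise only for (2). Use $v$ and $p$ from (13). Suppose that $v=p=0$ at $(x_0,t_0)$, and that $v(\cdot,t_0)$ changes sign there, say from negative to positive.

The zeros of $p(\cdot,t_0)$ are isolated by Corollary 2. So the preceding argument applies to $p$ on a slightly larger interval, for times near $t_0$. We can therefore choose $s\in(t_1,t_0)$ such that all zeros of $v(\cdot,s)$ and $p(\cdot,s)$ in $[\alpha,\beta]$ are sign changes. The two functions then have no common zero, since $v(\cdot,s)$ would have a strict local extremum there. Thus all zeros of $v(\cdot,s)$ are simple.

Let $P$ be a positive solution of the equation for $p$. Define $X$ by
$$X_x=P,\qquad X_t=aP_x+\hat bP,\qquad X(x_0,t_0)=0.$$
The equation for $P$ makes these conditions compatible, and $X$ solves the same equation as $v$.

For small $\varepsilon>0$, the solution $v-\varepsilon X$ has exactly $\Sigma(s)$ sign changes at time $s$, and does not vanish on $\{\alpha,\beta\}\times[s,t_0]$. At $(x_0,t_0)$ it vanishes and has negative $x$-derivative. So it has at least $\Sigma(t_0)+2$ sign changes at time $t_0$. Lemma 6 and (14) give
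$$Z(t_1)\ge\Sigma(s)\ge\Sigma(t_0)+2\ge Z(t_2)+2.$$

**Periodic solutions.** By forward uniqueness and Theorem 3, a nonzero periodic solution vanishes identically at no time. Near any given time, apply the result above on one period whose endpoints are not zeros. This gives the drop at multiple zeros and local monotonicity of $Z$, which implies monotonicity. ∎
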